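\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bX}{\mathbf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
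\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Integrality of the RT invariants]{Integrality of the Reshetikhin--Turaev invariants\\ for all ribbon fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Reshetikhin--Turaev invariant of a closed 3-manifold with a colored link is shown to be an algebraic integer for every ribbon fusion category for which it is defined. This includes the Witten--Reshetikhin--Turaev invariants of all simple Lie algebras, at roots of unity of prime or composite order. We deduce it from the integrality of the mapping class group representations of an arbitrary modular category, which we also prove.
\end{abstract}

\maketitle
\addtocounter{section}{-1}

\section{Introduction}

The construction of Reshetikhin and Turaev \cite{RT,Tu,Br} starts from a ribbon fusion category $\cC$ with non-zero Gauss sums. It produces an invariant $\tau^{\cC}_{M,L}\in\C$ of a closed oriented 3-manifold $M$ containing a colored link $L$, normalized to be $1$ on $S^3$. When $\cC$ comes from the quantum group of a simple Lie algebra $\fg$ at a root of unity, this is the Witten--Reshetikhin--Turaev (WRT) invariant. The definition involves a division by a large power of a Gauss sum, and the integrality problem asks whether this denominator always cancels.

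The first answers concerned the projective WRT invariants at roots of unity of {\em prime} order. They are due to Murakami \cite{Mu} and Masbaum--Roberts \cite{MR} for $sl_2$, to Masbaum--Wenzl \cite{MW} and Takata--Yokota \cite{TY} for $sl_n$, and to Le \cite{Le} for all $\fg$. From these results Gilmer \cite{Gi}, Gilmer--Masbaum \cite{GM} and Chen--Le \cite{CL} obtained integral structures in the corresponding TQFTs.

For roots of unity of {\em arbitrary} order, two cases have been settled. One is the case of {\em integral homology spheres}, treated by Habiro \cite{Ha} for $sl_2$ and by Habiro and Le \cite{HL} for all $\fg$. The other is the case of {\em rank one}: after the work \cite{BL} on $SO(3)$, Beliakova, Chen and Le \cite{BCL} proved that the $SU(2)$ and $SO(3)$ invariants of all pairs $(M,L)$ are algebraic integers. As noted in \cite{BCL,HL}, their proof does not extend to higher rank. To our knowledge the problem has stayed open for general 3-manifolds in higher rank, and all the more for general categories.

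Here we remove the restrictions on the manifold, on the Lie algebra and on the order at the same time. In fact no quantum group is needed.

\begin{Thm}\label{main1}
Let $\cC$ be any ribbon fusion category over $\C$ with non-zero Gauss sums, for instance any modular category. Then $\tau^\cC_{M,L}$ is an algebraic integer for every closed connected oriented 3-manifold $M$ and every colored link $L\subset M$.

In particular, for every simple Lie algebra, the WRT invariant of $(M,L)$ and its projective version are algebraic integers at every root of unity at which they are defined.
\end{Thm}

In \cite{Gi,GM} invariant lattices are deduced from the integrality of the invariants. We go in the opposite direction, and first prove the following.

\begin{Thm}\label{main2}
Let $\cC$ be any modular category over $\C$. For every surface with colored marked points, the representation of the extended mapping class group given by $\cC$ preserves a lattice over the ring of integers of a number field. In particular, all its eigenvalues are algebraic units.
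\end{Thm}

Since $\tau^\cC_{S^3}=1$, no further divisibility can hold for all $M$. There is, however, an extra factor as soon as $M$ is not a rational homology sphere. Put $\cD=\tau^\cC_{S^1\times S^2}$; by this very formula the next result is optimal.

\begin{Thm}\label{main3}
If $\cC$ is modular and $b_1(M)>0$, then $\tau^\cC_{M,L}/\cD$ is an algebraic integer.
\end{Thm}

The Turaev--Viro invariant of a spherical fusion category $\cB$ equals $\tau^{Z(\cB)}_M/\dim\cB$, where $Z(\cB)$ is the Drinfeld center \cite{TV}. Hence it becomes an algebraic integer after multiplication by $\dim\cB$, and is itself one if $b_1(M)>0$.

The proofs rest on the following ideas. By the work of Gromov and Schoen \cite{GS}, a $p$-adic local system with unbounded monodromy on a projective manifold gives rise to non-zero symmetric differentials. We apply this to the local systems that a modular category defines on the moduli spaces of curves. The key new step is to show that the resulting differentials vanish. They are compatible with all degenerations of curves, and this is too much to ask of differentials of a fixed degree once the number of marked points, or the genus, is large. A separate argument inside the Drinfeld center handles the categories which are not modular.

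The closest precedent for the use of harmonic maps here is the work of Godfard \cite{Go1}, who combined archimedean non-abelian Hodge theory with Ocneanu rigidity to put Hodge structures on the same local systems. These local systems are expected to have a geometric origin \cite{Go2}, and Theorem \ref{main2} confirms a consequence of this expectation. Our argument in Section \ref{points} is modeled on the contractibility of the Ran space \cite{BD}. Raising the genus and then inverting the handle element, as we do in Section \ref{plane}, is a device familiar from Teleman's work \cite{Te}.

Section \ref{prelim} contains the definitions, the results we quote and a plan of the proof. In Section \ref{stable} we construct differentials on stable curves, and in Sections \ref{points} and \ref{plane} we prove the vanishing results. Theorem \ref{main2} is proved in Section \ref{mcg}. The last two sections prove Theorem \ref{main1}, first for modular categories (together with Theorem \ref{main3}) and then in general. The Appendix derives the properties of symmetric differentials that we need from the theory of harmonic maps.

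\section{The RT invariant and spectral differentials}\label{prelim}

\subsection{Notations}
Closed 3-manifolds are connected and oriented, and links are framed and oriented. Varieties are complex and quasi-projective. For complex numbers, $x\sim y$ means that $x$ is $y$ times a root of unity.

Let $\cC$ be a ribbon fusion category over $\C$. A simple object $X$ has a dimension $d_X$, which is a non-zero real algebraic integer, and a twist $\theta_X$, which is a root of unity by Vafa's theorem. Sums over objects run over the isomorphism classes of simple objects. The fusion algebra $R=K_0(\cC)\otimes\C$ is commutative and semisimple, and its characters satisfy $\chi(X^*)=\overline{\chi(X)}$. By Ocneanu rigidity, $\cC$ can be defined over a number field. For these facts see \cite{BK,ENO}. Set
$$
\Omega_\cC=\sum_X d_X\,X\in R,\qquad \dim\cC=\sum_X d_X^2,\qquad p_\pm=\sum_X\theta_X^{\pm1}d_X^2 .
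$$
We always assume that the Gauss sums $p_\pm$ are non-zero. We fix a square root $\cD$ of $p_+p_-$ and put $\kappa=p_+/\cD$. If $\cC$ is modular, then $\cD^2=\dim\cC$ and $\kappa$ is a root of unity. A modular category with $\kappa=1$ is called {\em anomaly free}.

\subsection{The RT invariant}
Write $\la\,\cdot\,\ra$ for the invariant of $\cC$-colored links in $S^3$, extended multilinearly to colors in $R$. Suppose $(M,L)$ results from $(S^3,L)$ by surgery on a link $J$, whose linking matrix has $\beta_+$ positive, $\beta_-$ negative and $\beta$ zero eigenvalues. Then
\begin{equation}\label{deftau}
\tau^\cC_{M,L}=\frac{\la J(\Omega_\cC)\cup L\ra}{p_+^{\beta_+}\,p_-^{\beta_-}\,\cD^{\beta}},
\end{equation}
where $J(\Omega_\cC)$ has all components colored by $\Omega_\cC$. Modularity is not needed for invariance \cite{Br}. If $M_c$ is obtained from $M$ by surgery on a knot $c$, then \eqref{deftau} gives
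\begin{equation}\label{surgery}
\tau^\cC_{M,\,L\cup c(\Omega_\cC)}=\kappa^{j}\,\cD\;\tau^\cC_{M_c,L}\quad\text{for some integer } j .
\end{equation}

Consider the quantum group of $\fg$ at a root of unity for which the fundamental alcove is non-empty. Its tilting modules modulo negligible morphisms form a ribbon fusion category \cite{AP,Sa}. The WRT invariant is \eqref{deftau} for this category, and the projective WRT invariant is \eqref{deftau} for the subcategory of modules with weights in the root lattice. Each is defined when the Gauss sums do not vanish. A color outside the alcove can be replaced by $0$ or by $\pm$ a color inside. For $sl_2$ our normalization is that of \cite{BCL}.

\subsection{The modular functor}\label{functor}
Let $\cC$ be modular. Let $\Sigma$ be a closed oriented surface with marked points, each carrying a non-zero tangent vector (a {\em framing}), and colored by objects $\bX=(X_1,\dots,X_n)$. The TQFT of $\cC$ provides a finite dimensional space $V(\Sigma;\bX)$, additive in each color and multiplicative under disjoint union. The mapping classes which preserve framings and colors act projectively on it. More precisely, there is a representation $\rho$ of a central extension, the {\em extended mapping class group}, whose central kernel acts by powers of $\kappa$. If $\cC$ is anomaly free, the mapping class group itself acts. We use the following standard properties, see \cite[Chapters IV, V]{Tu} and \cite[Chapters 4, 5]{BK}.

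\begin{enumerate}
\item[(V1)] Let $\Sigma_c$ be obtained by cutting $\Sigma$ along a simple closed curve $c$ and gluing in two marked discs. Then
$$V(\Sigma;\bX)=\bigoplus_\mu V(\Sigma_c;\bX,\mu,\mu^*),$$
compatibly with the diffeomorphisms supported away from $c$. The Dehn twist $T_c$ whose mapping cylinder is given by $(-1)$-surgery on $c$ acts on the $\mu$-summand by $\theta_\mu$. A colored copy of $c$ acts there by the same scalar as a meridian with that color acts on a $\mu$-colored strand.
\item[(V2)] Points colored by $\one$ can be erased, and $V(S^2;X,Y,\mu^*)\cong\Hom(\mu,X\otimes Y)$. The space $V(-\Sigma;\bX^*)$ is dual to $V(\Sigma;\bX)$.
\item[(V3)] A connected cobordism from $(\Sigma;\bX)$ to itself, containing a colored tangle, defines an operator on $V(\Sigma;\bX)$, and gluing corresponds to composition. The trace of this operator is $\cD^{-1}\tau^\cC$ of the pair obtained by identifying the two ends. Both statements hold up to powers of $\kappa$.
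\end{enumerate}
All these data are defined over one number field $K$.

\subsection{Spectral differentials}
A local system on a smooth variety $B$ is {\em finite at infinity} if, in some smooth normal crossing compactification, the loops around the boundary components have monodromy of finite order. Since the local fundamental groups at the boundary are abelian, an equivalent condition is that the pullback to every smooth curve has monodromy of finite order at the punctures. The property is thus preserved by pullback, and can be checked on a dense Zariski open subset.

\begin{thm}\label{spec}
Let $K_\fp$ be a finite extension of $\Q_p$. To every $K_\fp$-local system $\cV$ of rank $N$ on a smooth connected variety $B$, finite at infinity, one can attach algebraic symmetric differentials
$$s_k(\cV)\in H^0(B,\Sym^k\Omega^1_B),\qquad k\ge1,$$
with the following properties.
\begin{enumerate}
\item[(a)] $s_k(f^*\cV)=f^*s_k(\cV)$ for every morphism $f$ of smooth varieties.
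\item[(b)] $s_k(\cV\oplus\cV')=s_k(\cV)+s_k(\cV')$.
\item[(c)] At every point of $B$ there are cotangent vectors $\omega_1,\dots,\omega_N$ such that $s_k(\cV)=\sum_j\omega_j^k$ at this point, for all $k$.
\item[(d)] If all $s_k(\cV)$ vanish, then the monodromy group of $\cV$ is bounded.
\end{enumerate}
\end{thm}

We claim no novelty for this theorem. The construction goes back to \cite{GS,Ka,Ey}, and the $s_k$ are the power sums of the roots of the characteristic polynomial studied in \cite{BBT}. Because we need (a) for arbitrary morphisms, we include a derivation in Appendix \ref{app}. Applying (a) to a finite \'etale cover, we see that $s_k$ does not change when $\cV$ is tensored with a rank one local system of finite order.

\subsection{Strategy for the proof of Theorems \ref{main1} and \ref{main2}}
An open book decomposition expresses $\tau^\cC_{M,L}$ as a combination of traces of mapping classes, with coefficients $d_\lambda$ and without any denominator. So the main task is to prove that $\rho$ is bounded at each prime $\fp$ of $K$, that is, by Theorem \ref{spec}, that the $s_k$ vanish on moduli space.

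A cotangent vector to moduli space at a curve $C$ is a quadratic differential on $C$. Hence $s_k$ determines a $2k$-differential $Q_k$ on $C$. We fix a point $x\in C$ and study the value $Q_k(x)$. As a function of one marked point it has at most $k$ poles, and this forces it to be independent of the marked points. It follows that $Q_k=0$ in genus zero. As a function of a plane curve through $x$ it depends only on the $(2k+1)$-jet of the equation at $x$. A general jet is realized by a curve whose component through $x$ is rational, and this reduces all genera to genus zero.

\section{Differentials on stable curves}\label{stable}

In Sections \ref{stable}--\ref{plane} we fix an anomaly free modular category $\cC$ defined over $K$ and a prime $\fp$ of $K$. The spaces $V(\Sigma;\bX)$ are taken over the completion $K_\fp$. Let $r$ be a positive integer with $\theta_X^r=1$ for all simple $X$.

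\subsection{Smooth curves}
Let $2g-2+n>0$ and fix colors $\bX=(X_1,\dots,X_n)$. Consider a family of smooth $n$-pointed curves $C_b$ of genus $g$ over a smooth variety $B$, with algebraic framings along the marked sections. The spaces $V(C_b;\bX)$ form a local system $\cV_B$.

This local system is finite at infinity. Indeed, by stable reduction, some power of the monodromy around a puncture of a curve in $B$ is a product of Dehn twists along disjoint curves, including small circles around the marked points. Such a product acts with finite order by (V1).

If the colors are simple, a change of framings tensors $\cV_B$ with a rank one local system of order dividing $r$. By additivity, $s_k(\cV_B)$ is independent of the framings for all colors. Framings exist Zariski locally, so by Theorem \ref{spec}\,(a) we obtain a section
$$s_k(g;\bX)\in H^0(\cM_{g,n},\Sym^k\Omega^1)$$
on the moduli stack, whose pullback to every $B$ as above is $s_k(\cV_B)$.

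\subsection{Extension to the boundary}
We recall some deformation theory, see \cite[Chapters XI, XIII]{ACG}. The fiber of the logarithmic cotangent bundle $\Omega^1(\log)$ of $\Mb_{g,n}$ at a stable curve $(C,z_1,\dots,z_n)$ is
$$H^0\big(C,\omega_C^{2}(z_1+\dots+z_n)\big).$$
Let $C_v$ be the components of the normalization of $C$, marked by the $z_i$ and by the preimages of the nodes. The cotangent space of the boundary stratum through $C$ embeds naturally in this fiber. Its image is the direct sum over $v$ of the spaces of quadratic differentials on $C_v$ with at most simple poles at the marked points. The summand for $v$ is the cotangent space of the moduli space of $C_v$.

Multiplication of differentials maps $\Sym^k$ of the fiber to $H^0(C,\omega_C^{2k}(k\sum z_i))$.

\begin{prop}\label{fact}
(a) The section $s_k(g;\bX)$ extends to a section of $\Sym^k\Omega^1(\log)$ on $\Mb_{g,n}$. By multiplication it therefore defines, on every stable pointed curve, a differential
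$$Q_k(C;\bX)\in H^0\big(C,\omega_C^{2k}(k\textstyle\sum z_i)\big),$$
and in any family of stable curves these form a regular section over the total space.

(b) For every component $C_v$ of the normalization of $C$,
\begin{equation}\label{eqfact}
Q_k(C;\bX)|_{C_v}=\sum_{\mu}\Big(\prod_{w\ne v}\dim V(C_w;\bX,\mu)\Big)\,Q_k(C_v;\bX,\mu).
\end{equation}
Here $\mu$ runs over all ways to color the two branches of each node by mutually dual simple objects, and each component carries the colors of the points lying on it.
\end{prop}

\begin{proof}
Let $C$ have $m$ nodes. Choose an \'etale chart $B\to\Mb_{g,n}$ with a point $b$ over $C$, and functions $q_1,\dots,q_m$, forming part of an \'etale coordinate system, such that $q_i=0$ is the locus where the $i$-th node persists. After passing to an \'etale neighborhood of $b$, we may assume the following: the boundary is $q_1\cdots q_m=0$, the marked sections are framed, and the stratum $Z=\{q_1=\dots=q_m=0\}$ is connected. We may also assume that over $Z$ the components and the branches at the nodes are individually defined, and that the branches are framed. Then $Z$ is \'etale over the product of the moduli stacks of the $C_v$.

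Let $B'\to B$ be the smooth cover given by $y_i^r=q_i$, and identify $Z$ with $\{y_1=\dots=y_m=0\}\subset B'$. The monodromy around $y_i=0$ is the $r$-th power of a Dehn twist, which acts trivially. So our local system extends to a local system $\cV'$ on all of $B'$, finite at infinity, and $s_k(\cV')$ is regular on $B'$. We have $\Omega^1_{B'}\subset\Omega^1_{B'}(\log)$, and the latter bundle is the pullback of $\Omega^1_B(\log)$. Thus $s_k(g;\bX)$ is a rational section of $\Sym^k\Omega^1_B(\log)$ which becomes regular on a finite cover. Hence it is regular, which proves (a).

At $b$, the form $dy_i=y_i\,d\log y_i$ is zero in $\Omega^1_{B'}(\log)$. Consequently the value of $s_k(g;\bX)$ at $b$ is the image of the restriction of $s_k(\cV')$ to $Z$, under the embedding of the cotangent space of the stratum. By Theorem \ref{spec}\,(a) this restriction is $s_k(\cV'|_Z)$.

To find $\cV'|_Z$, push a loop in $Z$ slightly into the locus of smooth curves. Its monodromy is obtained by gluing the monodromies of the framed components $C_w$, and then composing with twists along the vanishing cycles. By (V1) it preserves the decomposition according to $\mu$, and on each summand the twists contribute an $r$-th root of unity. Therefore
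$$\cV'|_Z\cong\bigoplus_\mu\ \ell_\mu\otimes\bigotimes_w\cV_{w,\mu},$$
where $\cV_{w,\mu}$ has fiber $V(C_w;\bX,\mu)$ and $\ell_\mu$ has rank one and finite order.

Evaluation of quadratic differentials at an unmarked point of $C_v$ is a tangent vector to $Z$ in the direction of the moduli of $C_v$. To evaluate $s_k(\cV'|_Z)$ on it we may pull back to the fiber on which the $C_w$, $w\ne v$, are constant. There the $\mu$-summand is a sum of $\prod_{w\neq v}\dim V(C_w;\bX,\mu)$ copies of $\cV_{v,\mu}$, up to rank one factors of finite order. Now \eqref{eqfact} follows from Theorem \ref{spec}\,(a),\,(b).
\end{proof}

The differential $Q_k$ does not depend on the ordering of the marked points. It is additive in each color, so we extend it multilinearly to colors in $R$.

\section{Independence of the marked points}\label{points}

Let $C$ be a smooth connected projective curve. A {\em configuration} is a finite set $A\subset C$ of at least three points, each colored by an element of $R$. We write $Q_k(A)$ for the corresponding differential, and $A\cup a_z$ for the configuration with an additional point $z$ of color $a$.

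\begin{prop}\label{ran}
For each $k$ there is a linear map $\Lambda_k:R\to H^0(C,\omega_C^{2k})$ such that
$$Q_k(A)=\Lambda_k(a_1a_2\cdots a_n)$$
for every configuration $A$ with colors $a_1,\dots,a_n$. In particular, $Q_k(A)=0$ if $C=\PP^1$.
\end{prop}

\begin{proof}
Fix $x\in C$ and a non-zero tangent vector at $x$. For $x\notin A$ let $F(A)\in\C$ be the value of $Q_k(A)$ on this vector. We first establish the following.
\begin{itemize}
\item[($*$)] The function $z\mapsto F(A\cup a_z)$ is rational on $C$. Its only possible pole is at $x$, of order at most $k$. Its value at a point $z_i\in A$ is $F(A')$, where $A'$ is $A$ with the color of $z_i$ multiplied by $a$.
\end{itemize}
As $z$ runs over $C$, we get a family of stable curves whose total space is $C\times C$ blown up at the points $(z_i,z_i)$. The constant section $x$ misses the exceptional curves and the sections $z_i$. It meets the diagonal once, transversally, over $z=x$. The relative dualizing sheaf is constant along it. So Proposition \ref{fact}\,(a) shows that our function is a section of $\cO_C(kx)$. The fiber over $z_i$ is $C$ with a three-pointed sphere attached at $z_i$, and the value there is given by \eqref{eqfact} and (V2). This proves ($*$).

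Let $e_1,e_2,\dots$ be the primitive idempotents of $R$. They form a basis, so we may assume that all colors are among them. We claim that
\begin{equation}\label{add}
F(A\cup (e_i)_z)=\delta_{ij}\,F(A)\qquad\text{whenever the color $e_j$ occurs in $A$.}
\end{equation}
By ($*$), the difference of the two sides is a rational function of $z$ with at most $k$ poles, which vanishes at every point of $A$ colored by $e_j$. This proves \eqref{add} if there are more than $k$ such points. We now use descending induction on their number. By the induction hypothesis,
$$F(A\cup(e_j)_w\cup(e_i)_z)=\delta_{ij}\,F(A\cup(e_j)_w).$$
Let $w$ tend to a point of $A$ colored by $e_j$. Since $e_j^2=e_j$, ($*$) gives \eqref{add} for $A$.

Suppose two different colors $e_i,e_j$ occur in $A$. Add a point of color $e_j$, which does not change $F$, and then use \eqref{add} to remove a point of color $e_i$. We get $F(A)=0$. Next suppose that two configurations $A,A'$ have all their points colored by $e_i$. Then \eqref{add} gives $F(A)=F(A\cup A')=F(A')$.

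Since $x$ was arbitrary, $Q_k(A)=0$ in the first case and $Q_k(A)=Q_k(A')$ in the second. Call this common differential $\Lambda_k(e_i)$. Taking $A$ and $A'$ disjoint, we see that it has no poles. The last assertion holds because $H^0(\PP^1,\omega^{2k})=0$.
\end{proof}

\section{Reduction to genus zero}\label{plane}

\subsection{Plane curves}
We now consider $Q_k$ on stable curves without marked points.

\begin{prop}\label{planeprop}
Let $C\subset\PP^2$ be an irreducible nodal curve of degree $d\ge4k+2$. Then $Q_k(C)=0$.
\end{prop}

\begin{proof}
Use affine coordinates $(s,t)$. The curves of degree $d$ which are smooth at the origin with tangent line $s=0$ form the affine space $P_d$ of polynomials
$$F=s+\sum_{2\le i+j\le d}c_{ij}\,s^it^j .$$
Let $C_F$ be the projective curve of degree $d$ defined by $F$. On the open set $U\subset P_d$ where $C_F$ is stable, write
$$Q_k(C_F)=f(F)\,dt^{2k}\quad\text{at the origin.}$$
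By Proposition \ref{fact}\,(a), $f$ is regular on $U$. Any smooth point of $C$, with its tangent, can be moved to this position by $PGL_3$. So it suffices to prove that $f=0$. Put $m=2k+1$.

\smallskip
{\em Step 1: $f$ is a polynomial.} In the space of all curves of degree $d$, the singular ones form an irreducible hypersurface whose general member is irreducible with a single node. So the non-stable curves have codimension at least two. The same then holds in the space of pairs (curve, smooth point on it), which is smooth over the space of curves. This space of pairs is a $PGL_3$-equivariant bundle over the flag variety, with fiber $P_d$. Hence $P_d\setminus U$ has codimension at least two, and $f$ extends to a polynomial on $P_d$.

\smallskip
{\em Step 2: $f$ depends only on the $c_{ij}$ with $i+j\le m$.} For $\lambda\in\C^*$ let $F_\lambda(s,t)=\lambda^{-1}F(\lambda s,\lambda t)$. Its coefficients are $\lambda^{i+j-1}c_{ij}$. Multiplication by $\lambda$ is an isomorphism $C_{F_\lambda}\to C_F$ which pulls $dt$ back to $\lambda\,dt$. Hence $f(F_\lambda)=\lambda^{2k}f(F)$. All the weights $i+j-1$ are positive, so only variables of weight at most $2k$ occur in $f$.

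\smallskip
{\em Step 3: a general jet lies on a rational nodal curve.} Near the origin $C_F$ is a graph $s=\varphi_F(t)$ with $\varphi_F=O(t^2)$. Let $j(F)\in\C^{m-1}$ be the class of $\varphi_F$ modulo $t^{m+1}$. The map $j:P_d\to\C^{m-1}$ is polynomial and surjective.

Consider the affine space of parametrized curves $s=a(u)/c(u)$, $t=b(u)/c(u)$, where $a,b,c$ are polynomials of degree at most $m$ with $a=O(u^2)$, $b=u+O(u^2)$ and $c(0)=1$. Taking the $m$-jet of $s$ as a function of $t$ maps this space onto $\C^{m-1}$, as one sees from $b=u$, $c=1$. A general member parametrizes birationally a nodal curve of degree $m$ which is smooth at the origin. Indeed, this condition is open, and it is satisfied in suitable coordinates by a general plane projection of the rational normal curve of degree $m$. It follows that for general $F\in P_d$ there is $F_1\in P_m$, defining a rational nodal curve, with $j(F_1)=j(F)$.

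\smallskip
{\em Step 4: conclusion.} Take such $F$ and $F_1$. Let $F_2$ be a general polynomial of degree $d-m$ with $F_2(0)=1$. It defines a smooth curve transverse to $C_{F_1}$, so $F_1F_2\in U$. The origin lies on a rational component of $C_{F_1F_2}$. By \eqref{eqfact} and Proposition \ref{ran}, $f(F_1F_2)=0$. Since $f$ is a polynomial, this holds for all $F_2$ of degree at most $d-m$ with $F_2(0)=1$.

In $\C[[s,t]]$, the polynomials $F$ and $F_1$ are the products of $s-\varphi_F(t)$ and $s-\varphi_{F_1}(t)$ with series of constant term $1$. As $j(F)=j(F_1)$ and $d-m\ge m$, we can choose $F_2$ so that $F_1F_2$ and $F$ agree up to degree $m$. By Step 2, $f(F)=0$. Thus $f$ vanishes at a general point of $P_d$, and so identically.
\end{proof}

\subsection{Arbitrary curves}

\begin{prop}\label{vanish}
For every smooth connected projective curve $C$ and every $k$, we have $\Lambda_k(\one)=0$.
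\end{prop}

\begin{proof}
Let $g$ be the genus of $C$. For any large $d$, embed $C$ by a line bundle of degree $d$ and take a general projection to the plane. The image is a nodal curve of degree $d$ with normalization $C$, see \cite[IV.3]{Har}. It has $\delta=\binom{d-1}{2}-g$ nodes. Put
$$H=\sum_\mu\mu\,\mu^*\in R .$$
By \eqref{eqfact} and Proposition \ref{ran}, the pullback to $C$ of $Q_k$ of the nodal curve is $\Lambda_k(H^\delta)$. By Proposition \ref{planeprop}, we get $\Lambda_k(H^\delta)=0$ for infinitely many $\delta$.

Every character of $R$ takes a positive value $\sum_\mu|\chi(\mu)|^2$ on $H$. Hence $H=\sum_h h\,\pi_h$, where $h$ runs over distinct positive numbers and the $\pi_h$ are orthogonal idempotents with sum $\one$. We have $\sum_h h^\delta\Lambda_k(\pi_h)=0$ for infinitely many $\delta$. If some $\Lambda_k(\pi_h)$ were non-zero, the term with the largest such $h$ would dominate this sum. So all of them vanish, and so does their sum $\Lambda_k(\one)$.
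\end{proof}

\section{Integrality of the mapping class group representations}\label{mcg}

\begin{prop}\label{bounded}
For every modular category defined over $K$, every prime $\fp$ and every connected $(\Sigma;\bX)$, the representation $\rho$ on $V(\Sigma;\bX)\otimes K_\fp$ has bounded image.
\end{prop}

\begin{proof}
We may assume that the colors are simple and that $V(\Sigma;\bX)\ne0$. We may also restrict to the finite index subgroup which fixes every marked point.

First let $\cC$ be anomaly free, and let $\Sigma$ have genus $g$ and no marked points. By Theorem \ref{spec}\,(c), at a smooth three-pointed curve $C$ we have $s_k(g;\one,\one,\one)=\sum_j\omega_j^k$ for some quadratic differentials $\omega_j$ independent of $k$. By Propositions \ref{ran} and \ref{vanish}, $\sum_j\omega_j(x)^k=0$ for every unmarked $x\in C$ and every $k\geq1$. Newton's identities give $\omega_j(x)=0$. Hence all $\omega_j$ vanish, and $s_k(g;\one,\one,\one)=0$.

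Now apply Theorem \ref{spec}\,(d) to the moduli space of curves of genus $g$ with three framed points. This is a smooth variety, and its fundamental group surjects onto the mapping class group of $\Sigma$. By (V2) the monodromy is the pullback of $\rho$. So $\rho$ is bounded.

If $\Sigma$ has marked points, remove small discs around them and double the resulting surface. By (V1), the space of the double contains $V(\Sigma;\bX)\otimes V(-\Sigma;\bX^*)$. The mapping classes of $\Sigma$, extended by the identity, act on this subspace through the first factor. The second factor is non-zero by (V2), so $\rho$ is again bounded.

Finally let $\cC$ be any modular category, and $\bar\cC$ its mirror image. The product $\cC\boxtimes\bar\cC$ is anomaly free. With the colors $X_i\boxtimes\one$ its representation is $\rho\otimes\bar\rho$, where $\bar\rho$ is the non-zero representation given by $\bar\cC$ for the unmarked surface. So $\|\rho(\phi)\|\,\|\bar\rho(\phi)\|$ is bounded, where $\|\cdot\|$ is the largest $\fp$-adic absolute value of a matrix entry. Our group is generated by the central kernel and by lifts of Dehn twists, all of which act with finite order. Hence $\det\bar\rho(\phi)$ is a root of unity and $\|\bar\rho(\phi)\|\ge1$. It follows that $\rho$ is bounded.
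\end{proof}

\subsection*{Proof of Theorem \ref{main2}}
Let $S$ be any $\cO_K$-lattice in $V(\Sigma;\bX)$. The extended mapping class group is finitely generated, so it preserves $S_\fp$ for all but finitely many $\fp$. At the remaining primes it is bounded by Proposition \ref{bounded}. Therefore $\sum_\phi\rho(\phi)S$ lies in $n^{-1}S$ for some integer $n>0$, and it is an invariant lattice. The eigenvalues of $\rho(\phi)$ and of its inverse are thus algebraic integers. \qed

\section{Proof of the integrality in the modular case}\label{modular}

Every $M$ has an open book decomposition with connected binding \cite{My}, and every link in $M$ is isotopic to a closed braid with respect to it \cite{Sk,Pa}. Let $\Sigma$ be the page, and $\bX$ the colors of the points $L\cap\Sigma$. The monodromy $\phi$ is a diffeomorphism of $\Sigma$ which fixes the boundary and permutes these framed points, preserving the colors. Let $\hat\Sigma$ be $\Sigma$ capped off by a disc with a marked center, and put
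$$V_\lambda=V(\hat\Sigma;\bX,\lambda).$$

\subsection*{Proof of Theorem \ref{main1} for modular $\cC$}
The pair $(M,L)$ is obtained from the mapping torus of $\phi$ on $\hat\Sigma$ by surgery on the circle traced out by the center of the disc. So (V3) and \eqref{surgery} give the familiar formula
\begin{equation}\label{book}
\tau^\cC_{M,L}\sim\sum_\lambda d_\lambda\,\tr\big(\rho(\phi)\,|\,V_\lambda\big);
\end{equation}
note that the factors $\cD^{-1}$ and $\cD$ cancel. The right hand side is an algebraic integer by Theorem \ref{main2}. \qed

\subsection*{Proof of Theorem \ref{main3}}
We use cyclic covers, following an idea of Gilmer (compare \cite{Gi}). Since $b_1(M)>0$, there is a connected oriented non-separating surface in $M$, transverse to $L$. Cutting along it gives a cobordism, and hence an operator $A$. Let $(M_n,L_n)$ be the associated $n$-fold cyclic cover, which is connected. By (V3), $\cD\tr A^n\sim\tau^\cC_{M_n,L_n}$, and this is an algebraic integer for all $n\geq1$.

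Thus, for every non-archimedean absolute value, the series $\sum_{n\ge1}\tr(A^n)t^n$ converges for $|t|<1$. It is a rational function with a pole at the inverse of each non-zero eigenvalue of $A$. Hence all eigenvalues have absolute value at most $1$, so they are algebraic integers. The same is then true of $\tr A\sim\tau^\cC_{M,L}/\cD$. \qed

\section{Proof of the integrality in the general case}\label{general}

Now $\cC$ is any ribbon fusion category with $p_\pm\ne0$. The results of Section \ref{functor} are not available for $\cC$, so we work in its Drinfeld center $\cZ$. There we split every Dehn twist into two commuting factors. The first factors will be used to build $(M,L)$, and the second ones to build $S^3$.

\subsection{The center}
For a fusion subcategory $\cB\subset\cZ$, let $\cB'$ be its centralizer. We use the following results of M\"uger \cite{M1,M2}.

The category $\cZ$ is modular, and it is anomaly free with $\cD_\cZ=\dim\cC$. It contains $\cC$ and its mirror image $\bar\cC$ as ribbon subcategories, and $\cC'=\bar\cC$. For every $\cB$ one has $\cB''=\cB$ and $\dim\cB\,\dim\cB'=\dim\cZ$. Let $\chi_Y(a)$ be the scalar by which an $a$-colored meridian acts on a strand with simple color $Y$. The $\chi_Y$ are all the characters of the fusion algebra of $\cZ$, and
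\begin{equation}\label{kill}
\chi_Y(\Omega_\cB)=\begin{cases}\dim\cB&\text{if }Y\in\cB',\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\cE=\cC\cap\bar\cC$, the subcategory of transparent objects of $\cC$. Then
\begin{equation}\label{omega}
\Omega_\cC\,\Omega_{\bar\cC}=\dim\cE\cdot\Omega_{\cE'},
\end{equation}
because $\chi_Y$ of either side is $\dim\cZ$ for $Y\in\cE$ and is $0$ otherwise.

We also use two standard rules, valid in any ribbon fusion category $\cB$ (see \cite{Br}). A $\cB$-colored strand slides over an $\Omega_\cB$-colored loop. Consequently, a $\mp1$-framed $\Omega_\cB$-colored unknot around $\cB$-colored strands equals $p_\mp(\cB)$ times a $\pm1$ full twist of these strands. We call the latter {\em blowing down}.

The next lemma is well known for modular categories, and the usual proof adapts.

\begin{lemma}\label{gauss}
The twist is trivial on $\cE$, we have $\cD^2=\dim\cC\,\dim\cE$, and $\kappa$ is a root of unity.
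\end{lemma}

\begin{proof}
Blowing down around a simple $X\in\cE$ gives $p_-=p_-\theta_X$, so $\theta_X=1$. By a handle slide, $p_+p_-$ is the value of the $\Omega_\cC$-colored Hopf link with framings $0$ and $1$. By \eqref{kill} this is $\dim\cC\sum_{X\in\cE}\theta_Xd_X^2=\dim\cC\,\dim\cE$.

Consider the following operators on the fusion algebra of $\cC$: the Hopf link matrix $S$, the diagonal matrix $\Theta$ of twists, the duality permutation $\iota$, and the projection $P$ given by multiplication by $\Omega_\cE/\dim\cE$. Evaluate a chain of three unknots whose middle component has color $\Omega_\cC$ and framing $0$ or $-1$. Using \eqref{kill} in the first case and blowing down in the second, we get
$$S^2=\cD^2P\iota,\qquad S\Theta^{-1}S=p_-\,\Theta S\iota^\ve\Theta,$$
where $\ve\in\{0,1\}$ depends on orientation conventions. The image of $P$ equals that of $S^2$, and is preserved by $S$ and $\iota$. It is also preserved by $\Theta$, since tensoring with objects of $\cE$ does not change twists. Let $n\ge1$ be its dimension. Taking determinants on it gives $(\det S)^2=\pm\cD^{2n}$ and then $\det S\sim p_-^n$. So $p_-/\cD=\kappa^{-1}$ is a root of unity.
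\end{proof}

\subsection{A trace formula}
Keep the notations $\Sigma,\bX,\phi$ of Section \ref{modular}, and let $g$ be the genus of $\Sigma$. From now on $V_\lambda$ and $\rho$ refer to the TQFT of $\cZ$. Thus $\lambda\in\cZ$, while the colors $\bX$ lie in $\cC$.

A tangle in $\Sigma\times[0,1]$ from $\bX$ to $\bX$ acts on $V_\lambda$. Let $\cA$ be the algebra spanned by the $\cC$-colored tangles. Let $\bar\cA$ be the algebra spanned by the vertical $\bX$-strands together with $\bar\cC$-colored links. The actions of $\cA$ and $\bar\cA$ commute, because $\bar\cC$-strands pass through $\cC$-strands. In the presence of such tangles, an $\cE$-colored loop matters only up to homotopy, since it passes through all strands and has trivial twist.

Write $\Sigma$ as a disc with $2g$ handles, and let $c_1,\dots,c_{2g}$ be simple loops, each running once over one handle. Let $\Pi$ be the product of these loops, all colored by $\Omega_\cE/\dim\cE$. It acts on $V_\lambda$ as an idempotent commuting with $\cA$ and $\bar\cA$. Put $W_\lambda=\Pi V_\lambda$.

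The open book with page $\Sigma$ and trivial monodromy is $N=\#^{2g}(S^1\times S^2)$. The closure of $a\in\cA$ is a combination $\hat a$ of links in $N$. For $b\in\bar\cA$ let $\hat b$ be its $\bar\cC$-colored part, viewed in $N$. We use the same $\cD$ for $\bar\cC$ as for $\cC$.

\begin{lemma}\label{trace}
For $a\in\cA$ and $b\in\bar\cA$,
$$\sum_\lambda d_\lambda\,\tr(ab\,|\,W_\lambda)=\tau^\cC_{N,\hat a}\;\tau^{\bar\cC}_{N,\hat b}\,.$$
\end{lemma}

\begin{proof}
As in \eqref{book}, the left hand side is the $\cZ$-invariant of $N$ with the closure of $ab\Pi$ inside. No root of unity appears, as $\cZ$ is anomaly free. Present $N$ by surgery on a $0$-framed unlink $U$ with $2g$ components, so that the $c_i$ are homotopic to the meridians of $U$. Move them to small meridians. By \eqref{kill} they turn the color $\Omega_\cZ$ of $U$ into $\Omega_{\cE'}$. By \eqref{omega}, each component of $U$ can then be replaced by two parallel copies, colored by $\Omega_\cC$ and $\Omega_{\bar\cC}$, at the cost of a factor $1/\dim\cE$. The $\cC$-colored and $\bar\cC$-colored sublinks can be pulled apart, so we obtain
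$$(\dim\cC\,\dim\cE)^{-2g}\,\la U(\Omega_\cC)\cup\hat a\ra\,\la U(\Omega_{\bar\cC})\cup\hat b\ra .$$
The first factor is $\cD^{-2g}\cD^{-2g}$ by Lemma \ref{gauss}.
\end{proof}

\subsection{Splitting of Dehn twists}
Let $c\subset\Sigma$ be a simple closed curve avoiding the marked points. Define $t_c^{\pm}\in\cA$ to be $c$ with framing $\mp1$ relative to $\Sigma$ and color $\Omega_\cC/p_\mp(\cC)$. Define $\bar t_c^{\,\pm}\in\bar\cA$ in the same way using $\bar\cC$.

\begin{lemma}\label{split}
On $W_\lambda$ the operators $t_c^\pm$ and $\bar t_c^{\,\pm}$ have finite order, and $t_c^\pm\,\bar t_c^{\,\pm}=\rho(T_c)^{\pm1}$.
\end{lemma}

\begin{proof}
The loops $c_i$ normally generate $\pi_1(\Sigma)$. So a copy of $c$ colored by $X\in\cE$ can be made trivial by homotopies and slides over the loops of $\Pi$. Hence it acts on $W_\lambda$ by $d_X$. By \eqref{kill}, $W_\lambda$ then lies in the sum of those summands of (V1) whose color $Y$ belongs to $\cE'$.

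By \eqref{omega}, such a $Y$ is a summand of $Y_1\otimes Y_2$ for some simple $Y_1\in\cC$ and $Y_2\in\bar\cC$. Since $\cC$ and $\bar\cC$ centralize each other, $\theta_Y=\theta_{Y_1}\theta_{Y_2}$. For the same reason, blowing down shows that $t_c^\pm$ and $\bar t_c^{\,\pm}$ act on the $Y$-summand by $\theta_{Y_1}^{\pm1}$ and $\theta_{Y_2}^{\pm1}$.
\end{proof}

\begin{lemma}\label{units}
Let $\beta\in\cA$ be a framed braid from $\bX$ to $\bX$, let $\gamma_1,\dots,\gamma_m$ be simple closed curves as above, and let $\ve_i=\pm$. Then all eigenvalues on $W_\lambda$ of
$$w=\beta\,t_{\gamma_1}^{\ve_1}\cdots t_{\gamma_m}^{\ve_m}\qquad\text{and}\qquad \bar w=\bar t_{\gamma_1}^{\,\ve_1}\cdots\bar t_{\gamma_m}^{\,\ve_m}$$
are algebraic units.
\end{lemma}

\begin{proof}
The braid $\beta$ acts as the corresponding point pushing mapping class. By Lemma \ref{split}, $w\bar w$ is the restriction to $W_\lambda$ of $\rho(\psi)$ for a mapping class $\psi$. By Theorem \ref{main2} the eigenvalues of $\beta$ and of $\rho(\psi)$ are units.

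Let $A\subset\End(W_\lambda)$ be the image of $\cA$. Since $\bar w$ commutes with $A$, conjugation by $w$ on $A$ agrees with conjugation by $\rho(\psi)$. So its eigenvalues are units. Let $E$ be a composition factor of the $A$-module $W_\lambda$, and $\alpha_1,\dots,\alpha_n$ the eigenvalues of $w$ on $E$. By Burnside's theorem $\End(E)$ is a quotient of $A$, so all the ratios $\alpha_i/\alpha_j$ are units. The determinant of $w$ on $E$ is a unit too, because this is true for each factor of $w$. Hence
$$\alpha_i^n=\det(w|E)\prod_j\frac{\alpha_i}{\alpha_j}$$
is a unit. Finally, $\bar w=w^{-1}\rho(\psi)$ is a product of two commuting operators whose eigenvalues are units.
\end{proof}

\subsection*{Proof of Theorem \ref{main1}}
The mapping class group of the unmarked page is generated by Dehn twists. So the monodromy $\phi$ is the product of a framed braid $\beta$ and of twists $T_{\gamma_i}^{\pm1}$ along curves avoiding the marked points. Let $w\in\cA$ be the corresponding element of Lemma \ref{units}. The pair $(M,L)$ is obtained from $(N,\hat\beta)$ by $\mp1$-surgeries on the $\gamma_i$, placed on successive pages. By \eqref{surgery} and Lemma \ref{gauss},
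$$\tau^\cC_{N,\hat w}\sim\tau^\cC_{M,L}.$$

The sphere $S^3$ also has an open book with page $\Sigma$, for example the one whose binding is the $(2,2g+1)$ torus knot. Write its monodromy as a product of Dehn twists, and let $b\in\bar\cA$ be the corresponding product of the elements $\bar t^{\,\pm}$. In the same way,
$$\tau^{\bar\cC}_{N,\hat b}\sim\tau^{\bar\cC}_{S^3}=1 .$$
Lemma \ref{trace} now gives
$$\tau^\cC_{M,L}\sim\sum_\lambda d_\lambda\,\tr(wb\,|\,W_\lambda).$$
The operators $w$ and $b$ commute, and their eigenvalues are algebraic integers by Lemma \ref{units}. Hence every trace on the right is an algebraic integer. \qed

\appendix
\section{Proof of Theorem \ref{spec}}\label{app}

\subsection{Preliminaries on harmonic maps}
Let $\cN$ be the space of ultrametric norms on $K_\fp^N$, that is, the enlarged Bruhat--Tits building of $GL_N(K_\fp)$. It is a CAT(0) space. The norms for which a given basis is orthogonal form an apartment $\R^N$, whose coordinates are the logarithms of the norms of the basis vectors. On the intersection of two apartments the coordinates differ by a permutation and a translation.

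Any two norms $\alpha,\alpha'$ lie in a common apartment. Let $\delta(\alpha,\alpha')\in\R^N$ be the vector from $\alpha$ to $\alpha'$, defined up to permutation. For $x\in\R^N$ let $\sigma_j(x)$ be the sum of the $j$ largest coordinates. Then $\sigma_j\delta(\alpha,\alpha')$ is the logarithm of the operator norm of the identity of $\bigwedge^jK_\fp^N$, taken from the norm induced by $\alpha$ to that induced by $\alpha'$. So $\sigma_j\delta$ satisfies the triangle inequality, with equality for $j=N$.

Write $x\prec y$ if $\sigma_j(x)\le\sigma_j(y)$ for all $j$, with equality for $j=N$. In that case $x$ lies in the convex hull of the permutations of $y$. Hence $|x|\le|y|$, with equality only if $x$ is a permutation of $y$.

A locally Lipschitz map $u$ from a complex manifold to $\cN$ is {\em pluriharmonic} if its composition with every holomorphic disc is harmonic, that is, energy minimizing on relatively compact subdiscs. A point is {\em regular} for $u$ if some neighborhood of it is mapped into one apartment. Let $B$ be a smooth projective variety, with universal cover $\tilde B$, and let $\varrho:\pi_1(B)\to GL_N(K_\fp)$ be a representation. We quote three facts.
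\begin{enumerate}
\item[(H1)] If $\varrho$ is semisimple, there is a $\varrho$-equivariant pluriharmonic map $\tilde B\to\cN$. This is due to Gromov and Schoen \cite[Section 7]{GS}; for this form see also \cite{BBT} and \cite[Theorem A]{DM}.
\item[(H2)] The non-regular points of a harmonic map form a closed set of Hausdorff codimension at least two \cite[Theorem 6.4]{GS}. This applies to pluriharmonic maps, which by Fubini's theorem are harmonic for the flat metric of any holomorphic chart.
\item[(H3)] Near almost every point, two $\varrho$-equivariant pluriharmonic maps take values in a common apartment and differ by a translation \cite[Theorem B]{DM}.
\end{enumerate}

\subsection{Projective varieties}
Let $u$ be pluriharmonic. Near a regular point its coordinates $u_1,\dots,u_N$ are pluriharmonic functions. So the $\omega_j=\partial u_j$ are holomorphic forms, well defined up to order. They are bounded on compact sets, since $u$ is locally Lipschitz. By (H2) and the removable singularity theorem for bounded holomorphic functions, their symmetric functions extend holomorphically everywhere. The polynomial $\prod_j(T-\omega_j)$ remains a product of linear factors in the limit. Thus the unordered tuple $\{\omega_j\}$ extends continuously to all points. Put $s_k(u)=\sum_j\omega_j^k$.

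\begin{lemma}\label{pull}
For every holomorphic map $f$ we have $s_k(u\circ f)=f^*s_k(u)$.
\end{lemma}

\begin{proof}
The difficulty is that the image of $f$ may contain no regular point of $u$. It suffices to check the identity on small discs in the regular set of $u\circ f$. So we may assume that $f$ is defined near a closed disc $\Delta$, that it takes values in a chart, and that $u^0=u\circ f$ takes values in one apartment.

For a small vector $a$ in the chart put $u^a=u\circ(f+a)$. These maps are harmonic and uniformly Lipschitz, and they tend uniformly to $u^0$ as $a\to0$. For $z\in\Delta$ and a unit vector $v\in\C$, let $\eta^a(z,v)\in\R^N$ be the decreasing arrangement of the numbers $2\operatorname{Re}\,((f+a)^*\omega_j)_z(v)$. It is continuous in $(a,z,v)$. If $f(z)+a$ is regular for $u$, it equals the derivative $\partial_vu^a(z)$ up to order.

Fix a segment $[z,z+hv]\subset\Delta$. By (H2) and Fubini's theorem, for almost every $a$ the map $f+a$ sends almost every point of the segment to a regular point. The triangle inequality then gives
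$$\sigma_j\delta\big(u^a(z),u^a(z+hv)\big)\le\int_0^h\sigma_j\big(\eta^a(z+tv,v)\big)\,dt,$$
with equality for $j=N$. Letting $a\to0$, dividing by $h$ and letting $h\to0$, we obtain
\begin{equation}\label{major}
\partial_vu^0(z)\prec\eta^0(z,v).
\end{equation}

Next we compare the energies $E$ on $\Delta$. Take the map equal to $u^0$ outside a thin collar of $\partial\Delta$, which interpolates along geodesics from $u^0$ to $u^a$ across the collar. It has the same boundary values as $u^a$. Once $|a|$ is smaller than the width of the collar, its Lipschitz constant is bounded independently of $a$ and of this width. Since $u^a$ minimizes energy, it follows that $\limsup_{a\to0}E(u^a)\le E(u^0)$.

For almost every $a$, the energy density of $u^a$ is $|\eta^a(z,v)|^2+|\eta^a(z,iv)|^2$ almost everywhere. Therefore
$$\int_\Delta|\eta^0(z,v)|^2+|\eta^0(z,iv)|^2\ \le\ \int_\Delta|\partial_vu^0|^2+|\partial_{iv}u^0|^2 .$$
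Together with \eqref{major}, this shows that $\partial_vu^0(z)$ is a permutation of $\eta^0(z,v)$, for all $z$ and $v$. So the tuples of real linear forms $\{du^0_j\}$ and $\{2\operatorname{Re}f^*\omega_j\}$ take the same unordered values on every vector. Hence they coincide, and the lemma follows.
\end{proof}

Now let $B$ be smooth and projective. Define $s_k(\cV)$ to be the descent to $B$ of $s_k(u)$, where $u$ is given by (H1) for the semisimplification of $\cV$. It is algebraic by GAGA, and independent of $u$ by (H3). Property (c) is clear. Property (b) follows by taking the direct sum of two norms.

The pullback of a semisimple local system by a morphism of smooth projective varieties is semisimple. Over $\C$ this follows from Corlette's theorem \cite{Co} (see \cite{Si}), and semisimplicity is unaffected by an embedding of fields $K_\fp\subset\C$. So Lemma \ref{pull} gives (a).

If all $s_k$ vanish, then all $\omega_j$ vanish and $u$ is constant. Thus the semisimplification preserves a norm. Put the monodromy of $\cV$ in block triangular form. After conjugation by a suitable block scalar matrix, finitely many generators of $\pi_1(B)$ and their inverses have integral entries. This proves (d).

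\subsection{The general case}
Let $\cV$ be finite at infinity on a smooth variety $B$. By Selberg's lemma there is a finite \'etale Galois cover $B_1\to B$ on which the monodromy group is torsion free. The local monodromies at infinity of $B_1$ are then trivial, so $\cV$ extends to a smooth projective normal crossing compactification of $B_1$. This defines $s_k$ on $B_1$.

Let $f:Y\to B$ be a morphism, and let $Y_1\to Y$ be such a cover for $f^*\cV$, with its compactification. Any component of $Y_1\times_BB_1$ has a smooth projective compactification which maps to those of $Y_1$ and $B_1$. The two pullbacks of the extended local systems agree there, since they agree on a dense Zariski open set. By the projective case, the two pullbacks of $s_k$ agree.

For $f=\mathrm{id}$ this shows that $s_k$ descends to $B$ and is independent of all choices. For general $f$ it proves (a). Properties (b), (c) and (d) can be checked on a finite \'etale cover, so they follow from the projective case. \qed

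\end{document}
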